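\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\K}{\mathcal K}
\newcommand{\MV}{\mathcal V}
\newcommand{\bK}{\mathbf K}
\newcommand{\bL}{\mathbf L}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\eps}{\varepsilon}
\newcommand{\iprod}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\lin}{lin}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\conv}{conv}

\begin{document}
\title{The Reverse Alexandrov--Fenchel Inequality\\ for Arbitrary Convex Bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the sharp upper bound for a mixed volume by a product of intrinsic
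volumes which was conjectured by Betke and Weil, Hug and Schneider, and
B\"or\"oczky and Hug, together with its equality cases and a stability estimate
of optimal order. None of the bodies is assumed to be a zonoid. As a consequence
we answer a question of Courtade on the volume of Minkowski sums with a ball.
\end{abstract}

\section{Introduction and Results}

The inequalities of Minkowski and of Alexandrov--Fenchel, which lie at the heart
of convex geometry, bound a mixed volume from below by the volumes of its
arguments. There is no such bound from above: two orthogonal intervals in the
plane have zero area and positive mixed area. The natural quantities for a
reverse inequality are the intrinsic volumes
$V_k(K)=\binom nk\kappa_{n-k}^{-1}V(K[k],B_2^n[n-k])$. Here $K[k]$ means that $K$
is repeated $k$ times, and $\kappa_j$ is the volume of the Euclidean unit ball
$B_2^j$. Our general reference for these notions is~\cite{Sch}.

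The starting point of this paper is a theorem of Artstein-Avidan, Florentin and
Ostrover~\cite[Theorem 1.2]{AFO}, which gives the sharp upper bound for
$V(K,Z,B_2^n[n-2])$ in terms of $V_1(K)V_1(Z)$ when $Z$ is a zonoid. We remove
the zonoid assumption, and allow any number of bodies with any multiplicities.
Denote by $\K^n$ the class of non-empty compact convex subsets of $\R^n$, $n\ge2$.

\begin{thm}\label{thm-RAF}
Let $K_1,\dots,K_m\in\K^n$, and let $\alpha_1,\dots,\alpha_m\ge1$ and $\beta\ge0$
be integers with $\alpha_1+\dots+\alpha_m+\beta=n$. Then
\begin{equation}\label{eq-RAF}
\frac{n!}{\alpha_1!\cdots\alpha_m!\,\beta!}\,
V(K_1[\alpha_1],\dots,K_m[\alpha_m],B_2^n[\beta])
\le\kappa_\beta\prod_{i=1}^mV_{\alpha_i}(K_i).
\end{equation}
If $\dim K_i<\alpha_i$ for some $i$, both sides vanish. Otherwise, equality holds
if and only if the affine hulls of $K_1,\dots,K_m$ are pairwise orthogonal.
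\end{thm}

The case $\beta=0$, with its equality conditions, is Conjecture~1.1 of
B\"or\"oczky and Hug~\cite{BH2}. It goes back to Betke and Weil~\cite{BW}, who
proved it in the plane. Hug and Schneider~\cite{HS} proved \eqref{eq-RAF} for
zonoids when all $\alpha_i=1$, and conjectured that it then holds for all convex
bodies. After~\cite{AFO}, B\"or\"oczky and Hug settled the case
$(\alpha_1,\alpha_2)=(1,n-1)$ in~\cite{BH1}. In~\cite{BH2} they proved
\eqref{eq-RAF} when all the bodies but one are zonoids, and also when $\beta=0$,
$\alpha_1=1$ and $K_3,\dots,K_m$ are zonoids. For general bodies, bounds with
larger constants follow from the B\'ezout-type inequalities of Xiao~\cite{Xiao}.
Taking $m=2$ and $\alpha_1=\alpha_2=1$ in Theorem~\ref{thm-RAF}, we obtain
\[
V(K,B_2^n[n-1])V(L,B_2^n[n-1])\ge
\frac{n-1}{n}\frac{\kappa_{n-1}^2}{\kappa_{n-2}}\,V(K,L,B_2^n[n-2])
\]
for all $K,L\in\K^n$. This also confirms the conjecture on spherical harmonics
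in~\cite[Section 3]{AFO}, which is a reformulation of the last inequality.

Theorem~\ref{thm-RAF} follows from a stronger statement, in which the bodies are
split into two arbitrary groups. For a $k$-tuple $\bK=(K_1,\dots,K_k)$ in $\K^n$,
$1\le k\le n$, set
\[
\MV(\bK)=\frac{n!}{(n-k)!\,\kappa_{n-k}}\,V(K_1,\dots,K_k,B_2^n[n-k]),
\]
so that $\MV(K[k])=k!\,V_k(K)$. For $k<n$ we normalize the mixed area measure to
have total mass $\MV(\bK)$,
\[
\mu_\bK=\frac{(n-1)!}{(n-k)!\,\kappa_{n-k}}\,S(K_1,\dots,K_k,B_2^n[n-k-1];\cdot),
\]
and we define the symmetric matrix
\begin{equation}\label{eq-T}
T_\bK=\int_{S^{n-1}}\bigl(I-(n-k)\,u\otimes u\bigr)\,d\mu_\bK(u).
\end{equation}
As we shall see, $T_\bK$ is positive semi-definite.

\begin{thm}\label{thm-main}
Let $\bK$ be a $k$-tuple and $\bL$ an $l$-tuple in $\K^n$, where $k,l\ge1$ and
$k+l\le n$. Then $\MV(\bK,\bL)\le\MV(\bK)\MV(\bL)$. More precisely,
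\begin{equation}\label{eq-main}
\MV(\bK)\MV(\bL)-\MV(\bK,\bL)\ \ge\ \frac{\tr(T_\bK T_\bL)}{n(n+1)}\ \ge\ 0.
\end{equation}
If $\MV(\bK)\MV(\bL)>0$, then $\MV(\bK,\bL)=\MV(\bK)\MV(\bL)$ if and only if
$K_1+\dots+K_k$ and $L_1+\dots+L_l$ lie in orthogonal affine subspaces.
\end{thm}

The remainder in \eqref{eq-main} is a geometric counterpart of the trace which
appears in the proof of the mixed discriminant inequality
\cite[Theorem 1.1]{AFO}. The order $n^{-2}$ of its coefficient is optimal (see
Subsection~\ref{sec-examples}).

Our next result concerns Minkowski sums. Motivated by information theory,
Courtade asked whether $|A|\,|A+K+L|\le|A+K|\,|A+L|$ for all $K,L\in\K^n$ when
$A=B_2^n$ (see~\cite{FMZ}). Fradelizi, Madiman and Zvavitch~\cite{FMZ} proved this
when $K$ is a zonoid. The answer is positive in general.

\begin{cor}\label{cor-sums}
For every $n$-dimensional ellipsoid $\mathcal E$ and all $K_1,\dots,K_m\in\K^n$,
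\begin{equation}\label{eq-sums}
|\mathcal E|^{m-1}\,|\mathcal E+K_1+\dots+K_m|\le\prod_{i=1}^m|\mathcal E+K_i|,
\end{equation}
with equality if and only if at most one of the $K_i$ is not a point.
\end{cor}

For $n\ge4$ the ellipsoid cannot be replaced by an arbitrary
zonoid~\cite{Sko,FHM}, and a stronger conjecture of Courtade, containing an
additional term, is false for $n\ge3$~\cite{FHM}.

Finally, \eqref{eq-main} yields stability. Let $r_k(K)$ be the largest radius of
a $k$-dimensional ball in $K$. For subspaces $E_1,\dots,E_m$ whose dimensions add
up to $n$, let $[E_1,\dots,E_m]$ be the absolute value of the determinant formed
by orthonormal bases of the $E_i$.

\begin{thm}\label{thm-stab}
In Theorem~\ref{thm-RAF}, let $\beta=0$, $m\ge2$, and $\dim K_i\ge\alpha_i$ for
all $i$. Assume that the left-hand side of \eqref{eq-RAF} is at least $1-\eps$
times the right-hand side, where $0\le\eps<1$. Then there are subspaces $E_i$ of
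dimension $\alpha_i$ and points $z_i$ such that
\[
K_i\subset z_i+E_i+C\sqrt\eps\,r_{\alpha_i}(K_i)B_2^n
\quad\text{and}\quad [E_1,\dots,E_m]\ge1-C\eps,
\]
where $C$ depends only on $n$.
\end{thm}

For zonoids this was proved in~\cite{BH2}, with explicit constants and with
$\sqrt\eps$ in place of $\eps$ in the second estimate. Stability in the other
previously known cases is also studied in~\cite{BH1,BH2}. The order $\sqrt\eps$
in the inclusion is optimal (Remark~\ref{rem-sharp}).

To prove Theorem~\ref{thm-main} we place $\bK$ and $\bL$ in two orthogonal copies
of $\R^n$ in $\R^{2n}$, and rotate one copy onto the other. For polytopes, $\MV$
is a sum of volumes of faces weighted by external angles. The volumes decrease
during the rotation, and by a Schl\"afli-type formula the changes in the angles
cancel. This formula is derived in Section~\ref{sec-poly}. In
Section~\ref{sec-main} we prove Theorems~\ref{thm-main} and~\ref{thm-RAF}, in
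Section~\ref{sec-sums} Corollary~\ref{cor-sums}, and in Section~\ref{sec-stab}
Theorem~\ref{thm-stab}.

\medskip
\noindent{\bf Notations:} We write $|K|$ for the volume of $K\in\K^n$, $h_K$ for
its support function, and $\lin K$ for the linear span of $K-K$. For a tuple,
$\lin\bK=\lin(K_1+\dots+K_k)$ and $A\bK=(AK_1,\dots,AK_k)$. The orthogonal
projection onto $\lin F$ is $\Pi_F$, and $\|\cdot\|$ is the operator norm.
Integrals over a convex cone are taken with respect to Lebesgue measure on its
linear span (the unit mass, if the cone is $\{0\}$).

\section{Mixed Volumes of Polytopes}\label{sec-poly}

The number $\MV(\bK)$ is the coefficient of $s_1\cdots s_k$ in the polynomial
$V_k(s_1K_1+\dots+s_kK_k)$. In particular it does not depend on the dimension of
the ambient space. It is continuous, monotone and translation invariant in each
argument, and for intervals it is the volume of a parallelepiped. Hence
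\begin{equation}\label{eq-wedge}
\MV(\bK)\ge|x_1\wedge\dots\wedge x_k|\qquad\text{whenever } x_i\in K_i-K_i .
\end{equation}
Since mixed area measures are weakly continuous, $T_\bK$ is continuous in $\bK$
as well (see~\cite[\S5.1]{Sch} for these properties).

Let $1\le k<n$ and let $P\subset\R^n$ be a polytope, of any dimension. Denote by
$\mathcal F_k(P)$ the set of its $k$-dimensional faces, where $P$ counts as a face
of itself. The normal cone $N_F$ at $F\in\mathcal F_k(P)$ spans $(\lin F)^\perp$,
and the external angle at $F$ is $\gamma(F)=\int_{N_F}e^{-\pi|x|^2}dx$. Let
$\sigma_F$ be the restriction to $N_F$ of the uniform probability measure on the
unit sphere of $(\lin F)^\perp$; its mass is $\gamma(F)$. We recall
from~\cite[\S4.2]{Sch} that
\begin{equation}\label{eq-classical}
\begin{gathered}
V_k(P)=\sum_{F\in\mathcal F_k(P)}\Vol_k(F)\gamma(F),\\
S(P[k],B_2^n[n-k-1];\cdot)=\frac{(n-k)\kappa_{n-k}}{\binom{n-1}{k}}
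\sum_{F\in\mathcal F_k(P)}\Vol_k(F)\,\sigma_F .
\end{gathered}
\end{equation}

The two lemmas of this section are known in substance. The first is one of
McMullen's identities for Minkowski tensors~\cite{McM}. The second is a mixed
version, for linear deformations, of the higher Schl\"afli formulas
(cf.~\cite{CMS,SS}). We include the short proofs.

\begin{lem}\label{lem-balance}
For every polytope $P\subset\R^n$ and $1\le k<n$,
\[
\sum_{F\in\mathcal F_k(P)}\Vol_k(F)\int_{N_F}
\bigl(I-\Pi_F-2\pi\,x\otimes x\bigr)e^{-\pi|x|^2}dx=0 .
\]
\end{lem}

\begin{proof}[{\bf Proof of Lemma~\ref{lem-balance}}]
The facets of $N_F$ are the cones $N_G$, where $G\in\mathcal F_{k+1}(P)$ contains
$F$. The outer unit normal of $N_F$ along $N_G$, within $(\lin F)^\perp$, is
$-u_{F,G}$, where $u_{F,G}\in\lin G$ is the outer unit normal of $G$ at its facet
$F$. Given an $n\times n$ matrix $M$, apply the divergence theorem in
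$(\lin F)^\perp$ to the field $e^{-\pi|x|^2}(I-\Pi_F)Mx$. This gives
\[
\int_{N_F}\bigl(\tr(M(I-\Pi_F))-2\pi\iprod{Mx}{x}\bigr)e^{-\pi|x|^2}dx
=-\sum_{G\supset F}\int_{N_G}\iprod{Mx}{u_{F,G}}e^{-\pi|x|^2}dx .
\]
Multiply by $\Vol_k(F)$ and sum over $F$. The right-hand side then vanishes,
since each $G$ satisfies Minkowski's relation
$\sum_{F\subset G}\Vol_k(F)u_{F,G}=0$. As $M$ is arbitrary, the lemma follows.
\end{proof}

Now let $\bK$ be a $k$-tuple of polytopes and $P=K_1+\dots+K_k$. Every face of $P$
has the form $F=F_1+\dots+F_k$, where $F_i$ is a face of $K_i$. For $s_i>0$, the
faces of $\sum s_iK_i$ are the sets $\sum s_iF_i$, and their normal cones do not
depend on the $s_i$. For $F\in\mathcal F_k(P)$, let $w(F)$ be the coefficient of
$s_1\cdots s_k$ in $\Vol_k(\sum s_iF_i)$. This is $k!$ times a $k$-dimensional
mixed volume, so $w(F)\ge0$. Comparing coefficients in \eqref{eq-classical} and in
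Lemma~\ref{lem-balance}, we get
\begin{gather}
\MV(\bK)=\sum_Fw(F)\gamma(F),\qquad \mu_\bK=\sum_Fw(F)\sigma_F,\label{eq-faces}\\
\sum_Fw(F)\int_{N_F}\bigl(I-\Pi_F-2\pi\,x\otimes x\bigr)e^{-\pi|x|^2}dx=0,
\label{eq-balance}
\end{gather}
with sums over $\mathcal F_k(P)$. In polar coordinates,
$\int_{N_F}2\pi\,x\otimes x\,e^{-\pi|x|^2}dx=(n-k)\int u\otimes u\,d\sigma_F$.
Thus \eqref{eq-T}, \eqref{eq-faces} and \eqref{eq-balance} give
\begin{equation}\label{eq-T-faces}
T_\bK=\sum_Fw(F)\gamma(F)\,\Pi_F .
\end{equation}
By approximation, it follows that every $k$-tuple in $\K^n$ satisfies
\begin{equation}\label{eq-T-bounds}
0\le T_\bK\le\MV(\bK)\,I,\qquad \tr T_\bK=k\,\MV(\bK).
\end{equation}

\begin{lem}\label{lem-schlafli}
Let $\bK$ be a $k$-tuple of polytopes in $\R^n$ with sum $P$, where $k<n$, and let
$A_t$ be a smooth path of invertible matrices. For $F\in\mathcal F_k(P)$, let
$J_t(F)=\Vol_k(A_tF)/\Vol_k(F)$. Then
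\begin{equation}\label{eq-schlafli}
\frac{d}{dt}\MV(A_t\bK)=\sum_Fw(F)\,\frac{J_t(F)J_t'(F)}{|\det A_t|}
\int_{N_F}e^{-\pi|A_t^{-\top}x|^2}dx .
\end{equation}
\end{lem}

\begin{proof}[{\bf Proof of Lemma~\ref{lem-schlafli}}]
The normal cone of $A_tP$ at $A_tF$ is $A_t^{-\top}N_F$. By Jacobi's identity for
complementary minors of $A_t^\top A_t$ and its inverse, the Jacobian of
$A_t^{-\top}$ on $(\lin F)^\perp$ is $J_t(F)/|\det A_t|$. The external angle at
$A_tF$ is therefore
\[
\gamma_t(F)=\frac{J_t(F)}{|\det A_t|}\int_{N_F}e^{-\pi|A_t^{-\top}x|^2}dx .
\]
The weight of $A_tF$ is $w(F)J_t(F)$, so
$\MV(A_t\bK)=\sum_Fw(F)J_t(F)\gamma_t(F)$, and we have to show that
$\sum_Fw(F)J_t(F)\gamma_t'(F)=0$. To check this at $t=t_0$, replace $\bK$ by
$A_{t_0}\bK$ and $A_t$ by $A_tA_{t_0}^{-1}$. We may thus assume that $A_{t_0}=I$.
Set $M=A'_{t_0}$. The derivatives at $t_0$ of $J_t(F)$, $\det A_t$ and
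$|A_t^{-\top}x|^2$ are $\tr(M\Pi_F)$, $\tr M$ and $-2\iprod{Mx}{x}$, respectively.
Hence
\[
\gamma'_{t_0}(F)=-\int_{N_F}\bigl(\tr(M(I-\Pi_F))-2\pi\iprod{Mx}{x}\bigr)
e^{-\pi|x|^2}dx,
\]
and $\sum_Fw(F)\gamma'_{t_0}(F)=0$ by \eqref{eq-balance}.
\end{proof}

\section{The Reverse Inequality}\label{sec-main}

We begin with the lemma which is responsible for the equality cases.

\begin{lem}\label{lem-image}
Let $\bK$ be a $k$-tuple in $\K^n$ with $k<n$ and $\MV(\bK)>0$. Then the image of
$T_\bK$ is $\lin\bK$.
\end{lem}

\begin{proof}[{\bf Proof of Lemma~\ref{lem-image}}]
Approximating each $K_i$ from inside by polytopes, we see from
\eqref{eq-T-faces} that the image is contained in $\lin\bK$. It remains to show
that the kernel of $T_\bK$ is orthogonal to $\lin\bK$.

Let $u\in S^{n-1}$ and $A_t=I+(t-1)u\otimes u$ for $t\ge1$. Then $\det A_t=t$ and
$|A_t^{-\top}x|\ge|x|/t$. Moreover $J_t(F)^2=1+(t^2-1)|\Pi_Fu|^2$, so that
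$J_t(F)J_t'(F)=t|\Pi_Fu|^2$. For polytopes, \eqref{eq-schlafli} and
\eqref{eq-T-faces} give $\frac d{dt}\MV(A_t\bK)\le t^{n-k}\iprod{T_\bK u}{u}$.
Therefore
\begin{equation}\label{eq-stretch}
\MV(A_t\bK)\le\MV(\bK)+\iprod{T_\bK u}{u}\int_1^ts^{n-k}ds\qquad(t\ge1),
\end{equation}
and by continuity this holds for every $k$-tuple in $\K^n$.

Assume that $T_\bK u=0$. Then $\MV(A_t\bK)$ is bounded as $t\to\infty$. By
\eqref{eq-wedge}, applied to $A_t\bK$, every linearly independent system
$x_1,\dots,x_k$ with $x_i\in K_i-K_i$ must lie in $u^\perp$. Since $\MV(\bK)>0$,
such a system exists~\cite[Theorem 5.1.8]{Sch}. Any $y\in K_i-K_i$ either lies in
the span of the $x_j$, $j\ne i$, or can replace $x_i$ in this system. In both
cases $y\perp u$. Thus $u\perp\lin\bK$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{thm-main}}]
The second inequality in \eqref{eq-main} follows from \eqref{eq-T-bounds}. For
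the first we may assume, by continuity, that all the bodies are polytopes. Set
$P=\sum K_i$ and $Q=\sum L_j$, and consider in $\R^{2n}$ the $(k+l)$-tuple
\[
\bQ=\bigl(K_1\times\{0\},\dots,K_k\times\{0\},\ \{0\}\times L_1,\dots,
\{0\}\times L_l\bigr),
\]
whose sum is $P\times Q$. The $(k+l)$-dimensional faces of $P\times Q$ are the
products of faces $F\times G$ with $\dim F+\dim G=k+l$, and
$N_{F\times G}=N_F\times N_G$. The volume of $(\sum s_iF_i)\times(\sum s'_jG_j)$
is homogeneous of degree $\dim F$ in $(s_1,\dots,s_k)$. Hence the weight of
$F\times G$ is zero unless $\dim F=k$ and $\dim G=l$, in which case it is
$w(F)w(G)$. In particular, by \eqref{eq-faces},
\begin{equation}\label{eq-product}
\MV(\bQ)=\MV(\bK)\MV(\bL).
\end{equation}

For $0\le t\le1$ define
\[
A_t(x,y)=\bigl(x+ty,\sqrt{1-t^2}\,y\bigr),\qquad \varphi(t)=\MV(A_t\bQ).
\]
The function $\varphi$ is continuous, $\varphi(0)=\MV(\bK)\MV(\bL)$, and, since
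$\MV$ does not depend on the ambient space, $\varphi(1)=\MV(\bK,\bL)$. For $t<1$
we compute $\varphi'(t)$ from Lemma~\ref{lem-schlafli} in $\R^{2n}$. Note that
\[
A_t^\top A_t=\begin{pmatrix}I&tI\\ tI&I\end{pmatrix},\qquad
\det A_t=(1-t^2)^{n/2},\qquad |A_t^{-\top}z|^2\le\frac{|z|^2}{1-t}.
\]

Fix $F\in\mathcal F_k(P)$ and $G\in\mathcal F_l(Q)$. Let $D$ be the $k\times l$
matrix of inner products between orthonormal bases of $\lin F$ and $\lin G$. Its
singular values $c_1,\dots,c_r$, where $r=\min(k,l)\le n/2$, lie in $[0,1]$, and
$\sum c_i^2=\tr(\Pi_F\Pi_G)$. Writing $J_t=J_t(F\times G)$, we have
\[
J_t^2=\det\begin{pmatrix}I_k&tD\\ tD^\top&I_l\end{pmatrix}
=\prod_{i=1}^r(1-t^2c_i^2)\ \ge\ (1-t^2)^{n/2}=\det A_t .
\]
Consequently,
\[
-\frac{J_tJ_t'}{\det A_t}=\frac{J_t^2}{\det A_t}\sum_{i=1}^r
\frac{tc_i^2}{1-t^2c_i^2}\ \ge\ t\,\tr(\Pi_F\Pi_G).
\]
Moreover, the cone $N_F\times N_G$ has dimension $2n-k-l\le2n-2$, so by scaling
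\[
\int_{N_F\times N_G}e^{-\pi|A_t^{-\top}z|^2}dz\ \ge\ (1-t)^{n-1}\gamma(F)\gamma(G).
\]
We insert the last two estimates in \eqref{eq-schlafli}. As the weights are
non-negative, \eqref{eq-T-faces} yields
\begin{align*}
-\varphi'(t)&\ge t(1-t)^{n-1}\sum_{F,G}w(F)w(G)\gamma(F)\gamma(G)\tr(\Pi_F\Pi_G)\\
&=t(1-t)^{n-1}\tr(T_\bK T_\bL).
\end{align*}
Since $\int_0^1t(1-t)^{n-1}dt=\frac1{n(n+1)}$, inequality \eqref{eq-main} follows.

We turn to the equality case, for arbitrary bodies. If
$\MV(\bK,\bL)=\MV(\bK)\MV(\bL)>0$, then $\tr(T_\bK T_\bL)=0$ by \eqref{eq-main}.
The two matrices are positive semi-definite, so their images are orthogonal, and
$\lin\bK\perp\lin\bL$ by Lemma~\ref{lem-image}. Conversely, if
$\lin\bK\perp\lin\bL$, then $(x,y)\mapsto x+y$ is an isometry on
$\lin\bK\times\lin\bL$, whence $\MV(\bK,\bL)=\MV(\bQ)$. It remains to use
\eqref{eq-product}, which extends to all bodies by continuity.
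\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{thm-RAF}}]
Let $\bK_i=(K_i[\alpha_i])$. After multiplication by
$\alpha_1!\cdots\alpha_m!/\kappa_\beta$, inequality \eqref{eq-RAF} reads
$\MV(\bK_1,\dots,\bK_m)\le\prod_j\MV(\bK_j)$, which is trivial for $m=1$. For
$m\ge2$, let $\bL_i$ be the concatenation of the tuples $\bK_j$, $j\ne i$.
Theorem~\ref{thm-main} and induction on $m$ give, for each $i$,
\begin{equation}\label{eq-chain}
\MV(\bK_1,\dots,\bK_m)\le\MV(\bK_i)\MV(\bL_i)\le\prod_{j=1}^m\MV(\bK_j).
\end{equation}
The product is positive exactly when $\dim K_j\ge\alpha_j$ for all $j$. In that
case equality in \eqref{eq-RAF} forces $\lin K_i\perp\lin\bL_i$ for every $i$.
Conversely, for pairwise orthogonal bodies every step of the induction is an
equality.
\end{proof}

\subsection{Two examples}\label{sec-examples}

We first show that for $n=2d+1$ the coefficient $\frac1{n(n+1)}$ in
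\eqref{eq-main} cannot be replaced by anything larger than $\frac4{(n+1)^2}$. Let
$g$ be a standard Gaussian vector in $\R^n$. Then
\[
\MV(K)=\sqrt{2\pi}\,\E h_K(g),\qquad
\MV(K,L)=2\pi\,\E\bigl(h_K(g)h_L(g)-\iprod{\nabla h_K(g)}{\nabla h_L(g)}\bigr).
\]
The first formula is standard. The second follows, by integration by parts, polar
coordinates and approximation, from the formula
$V(K,L,B_2^n[n-2])=\kappa_n\int h_K(h_L+\frac1{n-1}\triangle_Sh_L)\,d\sigma$ for
smooth support functions, where $\sigma$ is the uniform probability measure on
$S^{n-1}$ (see~\cite[Section 3]{AFO}). In these terms, our rotation is for
$k=l=1$ the classical interpolation between independent and identical Gaussian
vectors.

Write $g=(g_0,g',g'')\in\R e\oplus\R^d\oplus\R^d$, with $|e|=1$, and let $B',B''$
be the unit balls of the last two summands. For $\eta>0$ take
$K=\conv(B'\cup\{\eta e\})$ and $L=\conv(B''\cup\{-\eta e\})$. The gradient
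$\nabla h_K(g)$ lies in $B'$ when $g_0<0$, and $\nabla h_L(g)$ lies in $B''$ when
$g_0>0$, so the two are almost surely orthogonal. Put $b=\E|g'|$ and
$p(s)=\E(\eta s-|g'|)_+$. Given $g_0$, the variables $h_K(g)$ and $h_L(g)$ are
independent, with means $b+p(g_0)$ and $b+p(-g_0)$. Since $p(s)p(-s)=0$,
\[
\MV(K)\MV(L)-\MV(K,L)=2\pi\,(\E p(g_0))^2 .
\]
By Lemma~\ref{lem-image} and symmetry, $\tr(T_KT_L)=\iprod{T_Ke}{e}^2$.
Differentiating \eqref{eq-stretch} at $t=1$, we get
\[
\iprod{T_Ke}{e}\ge\sqrt{2\pi}\,\E\bigl(\eta g_0\mathbf 1_{\{|g'|<\eta g_0\}}\bigr)
=(d+1+o(1))\sqrt{2\pi}\,\E p(g_0)\qquad(\eta\to0),
\]
because $\mathbb P(|g'|<s)/s^d$ is bounded and has a positive limit as $s\to0$.
This proves the claim.

Next, in analogy with Gram determinants, one may ask whether
Theorem~\ref{thm-main} extends to overlapping tuples, in the form
$\MV(A)\MV(A,K,L)\le\MV(A,K)\MV(A,L)$. This fails for $n\ge4$. Let $K=[0,e_1]$ and
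$L=[0,e_2]$, and let $A$ be the convex hull of $\pm\eta(e_1+e_2)$ and the unit
disc in the span of $e_3,e_4$. The first intrinsic volume of a right double cone
over the unit disc, with apexes at heights $\pm\eta$, is
\[
f(\eta)=4\int_0^1\max\bigl(\sqrt{1-z^2},\eta z\bigr)dz=\pi+2(\eta-\arctan\eta).
\]
Adjoining a unit interval $[0,u]$ to a tuple has the same effect on $\MV$ as
projecting the tuple onto $u^\perp$. Hence
\begin{align*}
\MV(A)\MV(A,K,L)-\MV(A,K)\MV(A,L)&=f(\sqrt2\eta)f(0)-f(\eta)^2\\
&=\tfrac{4\pi}{3}(\sqrt2-1)\eta^3+O(\eta^5),
\end{align*}
which is positive for small $\eta$.

\section{Volumes of Minkowski Sums}\label{sec-sums}

Theorem~\ref{thm-RAF} bounds every term in the expansion of the volume of a
Minkowski sum with a ball, and Corollary~\ref{cor-sums} follows by adding up
these bounds.

\begin{proof}[{\bf Proof of Corollary~\ref{cor-sums}}]
By affine invariance we may take $\mathcal E=B_2^n$. Put
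$q_j=\kappa_{n-j}/\kappa_n$. The Gamma function is strictly log-convex, so the
sequence $q_0=1,q_1,\dots,q_n$ is strictly log-concave, and $q_{i+j}<q_iq_j$
whenever $i,j\ge1$ and $i+j\le n$. Expand the volume into mixed volumes and apply
\eqref{eq-RAF}, omitting the bodies with $\alpha_i=0$ (recall that $V_0=1$). We get
\begin{align*}
\frac{|B_2^n+K_1+\dots+K_m|}{\kappa_n}
&\le\sum_{\alpha_1+\dots+\alpha_m\le n}q_{\alpha_1+\dots+\alpha_m}
\prod_{i=1}^mV_{\alpha_i}(K_i)\\
&\le\prod_{i=1}^m\sum_{j=0}^nq_jV_j(K_i)=\prod_{i=1}^m\frac{|B_2^n+K_i|}{\kappa_n},
\end{align*}
where the last step is Steiner's formula. If two of the bodies are not points,
their first intrinsic volumes are positive, and the second inequality is strict
since $q_2<q_1^2$. Otherwise \eqref{eq-sums} is clearly an equality.
\end{proof}

\begin{rem}
Expanding $V_j(K+L)$ in the same way gives, for all $K,L\in\K^n$,
\[
V_j(K+L)\le\sum_{i=0}^jV_i(K)V_{j-i}(L)=V_j(K\times L).
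\]
In particular, the Wills functional $W=\sum_jV_j$ satisfies $W(K+L)\le W(K)W(L)$.
For earlier results on the behavior of $W$ under sums and differences of sets,
see~\cite{Mou}.
\end{rem}

\section{Stability}\label{sec-stab}

In this section $C$ denotes constants which depend only on $n$ and may change
from line to line. For $\MV(\bK)>0$ we write $\bar T_\bK=T_\bK/\MV(\bK)$. If $\bK$
is a $k$-tuple, $k<n$, and $e\in S^{n-1}$, then $\MV(\bK,[0,e])$ is a constant
multiple of $\int|\iprod ue|\,d\mu_\bK(u)$, by the integral representation of
mixed volumes. The Cauchy--Schwarz inequality and \eqref{eq-T} therefore give
\begin{equation}\label{eq-CS}
\MV(\bK,[0,e])\le C\,\MV(\bK)\sqrt{1-\iprod{\bar T_\bK e}{e}} .
\end{equation}

\begin{proof}[{\bf Proof of Theorem~\ref{thm-stab}}]
We keep the notation of \eqref{eq-chain} and set $\delta=n(n+1)\eps$. The
assumption and \eqref{eq-chain} imply
$\MV(\bK_i,\bL_i)\ge(1-\eps)\MV(\bK_i)\MV(\bL_i)>0$. In the same way, splitting off
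all the tuples other than $\bK_i$ and $\bK_j$, we find
$\MV(\bK_i,\bK_j)\ge(1-\eps)\MV(\bK_i)\MV(\bK_j)$ for $i\ne j$. By \eqref{eq-main},
\begin{equation}\label{eq-traces}
\tr(\bar T_{\bK_i}\bar T_{\bL_i})\le\delta,\qquad
\tr(\bar T_{\bK_i}\bar T_{\bK_j})\le\delta\quad(i\ne j).
\end{equation}

Fix $i$ and put $k=\alpha_i<n$. Let $\lambda_1\ge\dots\ge\lambda_n$ be the
eigenvalues of $\bar T_{\bK_i}$, and let $H_i$ be the span of the first $k$ vectors
of a corresponding orthonormal eigenbasis. By \eqref{eq-T-bounds}, the $\lambda_p$
lie in $[0,1]$ and add up to $k$, while the diagonal entries of $\bar T_{\bL_i}$ in
this basis lie in $[0,1]$ and add up to $n-k$. Thus
\[
\sum_{p\le k}(1-\lambda_p)=\sum_{p>k}\lambda_p
\le\tr(\bar T_{\bK_i}\bar T_{\bL_i})\le\delta .
\]
It follows that $\bar T_{\bK_i}-\Pi_{H_i}$ has trace norm at most $2\delta$, and
then from \eqref{eq-traces} that
\begin{equation}\label{eq-H}
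\|\Pi_{H_i}\Pi_{H_j}\|^2\le\tr(\Pi_{H_i}\Pi_{H_j})\le5\delta\qquad(i\ne j).
\end{equation}
Moreover, \eqref{eq-CS} gives $\MV(\bK_i,[0,e])\le C\sqrt\eps\,\MV(\bK_i)$ for every
unit vector $e\in H_i$.

By John's theorem in the affine hull of $K_i$, there are a point $z_i$ and a
centered, possibly degenerate, ellipsoid $\mathcal E$ with
$\mathcal E\subset K_i-z_i\subset n\mathcal E$. Let $a_1\ge\dots\ge a_n\ge0$ be its
semi-axes, in the orthonormal directions $v_1,\dots,v_n$. Then
$0<a_k\le r_k(K_i)$, and comparison with a box shows that
$\MV(\bK_i)\le Ca_1\cdots a_k$. Set
\[
E_i={\rm span}\{v_1,\dots,v_k\},\qquad E_i'={\rm span}\{v_1,\dots,v_{k-1},v_{k+1}\}.
\]
We bound $\MV(\bK_i,[0,e])$ from below by \eqref{eq-wedge}, using the vectors
$a_pv_p$ and $e$. For every unit vector $e\in H_i$ this yields
\begin{equation}\label{eq-dist}
\dist(e,E_i)\le C\sqrt\eps,\qquad \frac{a_{k+1}}{a_k}\dist(e,E_i')\le C\sqrt\eps .
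\end{equation}
Since $\dim H_i=k$, we can choose such an $e$ orthogonal to $v_1,\dots,v_{k-1}$,
and then $\dist(e,E_i)^2+\dist(e,E_i')^2\ge1$. As $a_{k+1}\le a_k$,
\eqref{eq-dist} implies $a_{k+1}\le C\sqrt\eps\,a_k$. Therefore
\[
K_i-z_i\subset E_i+na_{k+1}B_2^n\subset E_i+C\sqrt\eps\,r_k(K_i)B_2^n .
\]

Finally, $E_i$ and $H_i$ have the same dimension, so the first inequality in
\eqref{eq-dist} means that $\|\Pi_{E_i}-\Pi_{H_i}\|\le C\sqrt\eps$. By
\eqref{eq-H}, $\|\Pi_{E_i}\Pi_{E_j}\|\le C\sqrt\eps$ for $i\ne j$. The Gram matrix
of the union of orthonormal bases of the $E_i$ is thus $I+R$, where $R$ has zero
diagonal and entries of absolute value at most $C\sqrt\eps$. The expansion of
$\det(I+R)$ has no linear term, and we conclude that
\[
[E_1,\dots,E_m]\ge[E_1,\dots,E_m]^2=\det(I+R)\ge1-C\eps. \qedhere
\]
\end{proof}

\begin{rem}\label{rem-sharp}
The order $\sqrt\eps$ is optimal for every choice of $\alpha_1,\dots,\alpha_m$.
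Start with the unit balls of pairwise orthogonal subspaces of dimensions
$\alpha_i$, and replace the first ball by its convex hull with $\pm\eta e$, where
$e$ is a unit vector in the second subspace. The mixed volume does not change,
since it depends only on the projection of $K_1$ onto the first subspace, while
$V_{\alpha_1}(K_1)$ is multiplied by $\sqrt{1+\eta^2}$. Thus $\eps\sim\eta^2/2$ as
$\eta\to0$. On the other hand $r_{\alpha_1}(K_1)=1$ for $\eta\le1$, and $K_1$
contains a ball of dimension $\alpha_1+1$ and radius $\eta/\sqrt{1+\eta^2}$.
\end{rem}

\end{document}
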